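\documentclass[11pt,a4paper,fleqn]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{EP}{Extension Problem}
\newtheorem*{LP}{Linearization Problem}
\theoremstyle{remark}
\newtheorem*{rmks*}{Remarks}
\newtheorem*{cmts*}{Comments}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\met}{\mathsf{g}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\Homeo}{Homeo}

\begin{document}

\title{Almost Actions on Hyperbolic Space and the Extension of Quasiconformal Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
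\maketitle

\begin{abstract}
We carry the method of recursive averaging over from almost representations of proper groupoids to proper almost actions of groups on hyperbolic space. As an application, we show that in every dimension a uniformly quasiconformal group of the sphere with small dilatation extends, as a group, to the ball, where it preserves a metric of curvature close to $-1$. In particular, compact groups of small dilatation are topologically conjugate to orthogonal groups. We also show that without a restriction on the dilatation the extension problem has a negative answer, on $S^n$ for every $n\geq5$ congruent to $0$ or $1$ modulo $4$.
\end{abstract}

\section{Introduction}\label{sec:intro}

A group of M\"obius transformations of $S^n$ extends to a group of isometries of hyperbolic $(n+1)$-space, and much of the theory of Kleinian groups rests on this fact. A \emph{quasiconformal group}, in the sense of Gehring and Palka \cite{GP76}, is a group of homeomorphisms all of which are $K$-quasiconformal for one and the same $K$. Each element of such a group extends quasiconformally from the sphere to the ball \cite{TV82}, but the known extension procedures do not respect composition. We shall be concerned with the following two questions. For general background, see \cite{GM87,Kap08,Tuk86}.

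\begin{EP} Does the action of a quasiconformal group on $S^n$ extend to a uniformly quasiconformal action on the ball $B^{n+1}$? Does it at least when $K$ is close to $1$? \end{EP}

\begin{LP} Is there a constant $K>1$, depending only on $n$, such that every finite, or compact, $K$-quasiconformal group of $S^n$ is topologically conjugate to a subgroup of $O(n+1)$? \end{LP}

The extension problem has an affirmative answer for any quasiconformal conjugate of a M\"obius group, since it is then enough to extend the conjugating map. This disposes of the case $n=2$, by a theorem of Sullivan and Tukia \cite{Sul81,Tuk80}, and of the quasisymmetric analogue for $n=1$, by a theorem of Markovic \cite{Mar06}. In higher dimensions it covers the groups whose radial limit set has positive measure \cite{Tuk86}. For $n\geq3$, however, there are quasiconformal groups which are not quasiconformal conjugates of M\"obius groups \cite{FS87,Mar86,Tuk81}, and McKemie \cite{McK87} showed that there are such groups for every $K>1$. Conjugation is therefore unavailable even for small dilatation. In the literature an invariant ball is sometimes simply assumed, as in \cite{BM01}. The difficulty of extending group actions from $S^3$ to $B^4$ is illustrated by Freedman's work \cite{Fre86}, which ties a topological version of the problem to four-dimensional surgery.

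As to the linearization problem, a restriction on $K$ is certainly needed. Every smooth action of a finite group is quasiconformal, and for $n\geq4$ such an action can have a knotted sphere as its fixed set \cite{Gif66}. Smooth actions which are $C^1$-close to orthogonal ones are linearizable \cite{GK73}, but a small dilatation does not even make the maps Lipschitz. The closest result we know of is due to Grillet \cite{Gri22}: actions of finite cyclic groups on closed $3$-manifolds by $(1+1/4000)$-bi-Lipschitz maps are conjugate to smooth actions. To our knowledge, both problems have remained open for $n\geq3$.

Our main result is an \emph{extension theorem}, Theorem~\ref{thm:extension} in section~\ref{sec:extension}. If $K$ is close enough to $1$, in terms of $n$ alone, then every $K$-quasiconformal group of $S^n$ extends to the ball, and the extended group preserves a complete Riemannian metric of curvature close to $-1$. The group need not be discrete, finitely generated, or torsion free. An affirmative solution of the linearization problem in all dimensions follows as Corollary~\ref{cor:linear}. The extension theorem is deduced from an \emph{almost action theorem}, Theorem~\ref{thm:almost}, which is proved in section~\ref{sec:almost} after the preliminaries of section~\ref{sec:prelim}. In section~\ref{sec:counter} we prove a \emph{nonextension theorem}, Theorem~\ref{thm:counter}, which answers the unrestricted extension problem in the negative: for $n\geq5$, $n\equiv0,1\pmod4$, there is an infinite dihedral quasiconformal group of $S^n$ that does not extend to the ball even as a convergence group. We do not decide whether groups of large dilatation always extend in the remaining dimensions $n\geq3$.

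Let us indicate where the ideas come from. Trentinaglia \cite{Tre24} corrects an almost representation $T$ of a proper groupoid by iterating the operation
\begin{equation}\label{eqn:linear}
 \hat T(g)=T(g)+\int c(sh)\,[T(gh)-T(g)T(h)]\,T(h)^{-1}\,dh,
\end{equation}
where $c$ is a normalized cutoff function and $sh$ is the source of the arrow $h$. Each step squares the defect. Earlier stability theorems of this kind are due to Grove, Karcher and Ruh \cite{GKR74}, de~la~Harpe and Karoubi \cite{dlHK77}, Kazhdan \cite{Kaz82}, and Zung \cite{Zun06}. We take three things from \cite{Tre24}. The first is the plan of solving an extension problem by extending only approximately and then averaging recursively. The second is that properness can replace compactness, through a cutoff function. This is essential here, because quasiconformal groups are in general not even amenable. The third is that the averages may be taken in an ambient vector space.

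Our setting adds two difficulties. The groupoid over which one would like to average is that of the very action to be constructed. The weights are therefore only approximately invariant and must be recomputed at every step; their failure of invariance turns out to enter only at second order. Moreover, our maps are nonlinear, so that every step loses a derivative. We deal with this as is customary in KAM theory, by working with holomorphic maps on shrinking domains. We avoid inverting these maps by using $T(h^{-1})$ in place of $T(h)^{-1}$, as Johnson \cite{Joh88} does for Banach algebras. The first approximation is the barycentric extension of Douady and Earle \cite{DE86}. The counterexample is independent of the averaging method. It is built from Cappell's manifolds \cite{Cap74}, by a mechanism akin to those used in \cite{BW08,CDK14} for finite group actions on aspherical manifolds.

\section{Quasiconformal groups and hyperbolic space}\label{sec:prelim}

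Throughout, $n\geq2$ is fixed, and all constants may depend on it.

\paragraph*{Quasiconformal groups.} We allow quasiconformal maps to reverse orientation, and we give $\Homeo(S^n)$ the topology of uniform convergence. We shall use the following standard facts \cite{GM87,Vai71}. The composite of a $K$- and a $K'$-quasiconformal map is $KK'$-quasiconformal. An $L$-bi-Lipschitz map in dimension $m$ is $L^{2m-2}$-quasiconformal. The $1$-quasiconformal homeomorphisms of $S^n$ are the M\"obius transformations. Finally, every sequence of $K$-quasiconformal homeomorphisms of a sphere has a subsequence $f_j$ that either converges uniformly to a $K$-quasiconformal homeomorphism or \emph{collapses}. The latter means that there are points $p$, $q$ such that $f_j\to p$ locally uniformly off $q$ and $f_j^{-1}\to q$ locally uniformly off $p$. In particular, the closure in $\Homeo(S^n)$ of a $K$-quasiconformal group is a $K$-quasiconformal group.

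By an \emph{extension} of a group $G\subset\Homeo(S^n)$ we mean an action of $G$ by homeomorphisms of the closed ball that restricts to the given action on $S^n$. It is \emph{quasiconformal} if its elements are $K'$-quasiconformal in the open ball for a common $K'$.

\paragraph*{Complex neighborhoods of hyperbolic space.} Write $t(z)$ for the last coordinate of $z\in\C^{n+1}$, $\lvert z\rvert$ for the hermitian norm, and $z\cdot z$ for the sum of the squares of the coordinates. Let
\[
 X=\{x\in\R^{n+1}:t(x)>0\},\qquad \met_0=\lvert dx\rvert^2/t(x)^2,\qquad o=(0,\dots,0,1),
\]
and let $d$ be the distance defined by the hyperbolic metric $\met_0$. We identify $S^n$ with $\R^n\cup\{\infty\}$ and the closed ball with $X\cup S^n$. For $x\in X$, the affine map $a_x(z)=x+t(x)(z-o)$ restricts to an isometry of $X$ taking $o$ to $x$. For $0<r\leq1/4$ put
\[
 U_r(x)=\{z\in\C^{n+1}:\lvert z-x\rvert<r\,t(x)\}=a_xU_r(o),\qquad X_r=\bigcup_{x\in X}U_r(x).
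\]
By Cauchy's estimates, if a holomorphic map is bounded by $M$ on $U_r(x)$, then its $k$th derivative is bounded on $U_{r/2}(x)$ by $M(r\,t(x))^{-k}$ times a constant depending on $k$. Note also that $\lvert\operatorname{Im}z\rvert<t(\operatorname{Re}z)/3$ on $X_{1/4}$.

\paragraph*{The barycentric extension.} Let
\[
 P(z,\zeta)=\frac{t(z)(1+\lvert\zeta\rvert^2)}{(z-\zeta)\cdot(z-\zeta)}\quad(\zeta\in\R^n),\qquad P(z,\infty)=t(z).
\]
This function is continuous and nowhere zero on $X_{1/4}\times S^n$, and it is holomorphic in $z$. If $\nu$ is the visual probability measure at $o$, then the visual measure at $x$ is $P(x,\cdot)^n\nu$. For $f\in\Homeo(S^n)$ and $x\in X$, the average of Busemann functions
\[
 y\longmapsto-\int\log P\bigl(y,f(\zeta)\bigr)\,P(x,\zeta)^n\,d\nu(\zeta)
\]
has exactly one critical point in $X$, and this point is nondegenerate. We denote it by $\ex(f)(x)$. The map $\ex(f)$ extends $f$ continuously to the closed ball. Moreover $\ex(\id)=\id$, and $\ex(\gamma f\gamma')=\gamma\ex(f)\gamma'$ for all isometries $\gamma,\gamma'$ of $X$. For all this see \cite[\S11]{DE86}.

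Let $\cN_K$ be the set of all $K$-quasiconformal $f$ with $\ex(f)(o)=o$. If $f$ is $K$-quasiconformal and $x\in X$, then
\begin{equation}\label{eqn:normalize}
 f_x:=a_y^{-1}fa_x\in\cN_K,\qquad\text{where }y=\ex(f)(x).
\end{equation}

\begin{lem}\label{lem:compact} The sets $\cN_K$ are compact. As $K\downarrow1$ they decrease to the group $\cN_1$ of isometries fixing $o$. \end{lem}

\begin{proof} In the ball model centered at $o$, the condition $\ex(f)(o)=o$ reads $\int f\,d\nu=0$. This condition is closed. It also rules out collapsing sequences, along which the integral tends to a unit vector. The second assertion holds because $1$-quasiconformal maps are M\"obius transformations. \end{proof}

\begin{lem}\label{lem:holomorphic} There are constants $0<\rho\leq1/8$ and $b\geq1$ with the following property. For every $2$-quasiconformal $f$, the map $\ex(f)$ extends holomorphically to $X_{2\rho}$. The extension is jointly continuous in $(f,z)$, and
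\[
 \lVert\ex(f)'(z)\rVert\leq b\,t\bigl(\ex(f)(x)\bigr)/t(x)\qquad\text{for all }x\in X,\ z\in U_\rho(x).
\]
\end{lem}

\begin{proof} The equation defining $y=\ex(f)(z)$ is
\[
 \int\frac{\partial_yP(y,f(\zeta))}{P(y,f(\zeta))}\,P(z,\zeta)^n\,d\nu(\zeta)=0.
\]
Its left-hand side is continuous in $(f,z,y)\in\Homeo(S^n)\times X_{1/4}\times X_{1/4}$ and holomorphic in $(z,y)$. Its derivative in $y$ is invertible at the real solutions. The implicit function theorem with a parameter therefore gives a solution near any $(f_0,x_0)$ with $x_0\in X$, continuous in $(f,z)$ and holomorphic in $z$. By local uniqueness this solution is real for real $z$, so it extends $\ex(f)$.

Since $\cN_2$ is compact, for some $\rho$ these extensions are defined and continuous on $\cN_2\times U_{2\rho}(o)$. Let $b$ bound their derivatives on $\cN_2\times U_\rho(o)$. For an arbitrary $2$-quasiconformal $f$, define $\ex(f)=a_y\ex(f_x)a_x^{-1}$ on $U_{2\rho}(x)$, in the notation of \eqref{eqn:normalize}. A nonempty intersection of two of these balls is convex and meets $X$, so the definitions agree on overlaps. The continuity and the estimate follow from the formula. \end{proof}

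\section{The almost action theorem}\label{sec:almost}

In this section $G$ is any second countable locally compact group, with left Haar measure $dh$.

\begin{defn}\label{defn:pseudo} A \emph{pseudoaction} of $G$ of \emph{width} $r\in(0,1/4]$ and \emph{bound} $b\geq1$ is a continuous map $G\times X_r\to\C^{n+1}$, $(g,z)\mapsto\varphi_gz$, holomorphic in $z$, such that $\varphi_1=\id$, $\varphi_g(X)\subset X$, and
\begin{equation}\label{eqn:bound}
 \lVert\varphi_g'(z)\rVert\leq b\,t(\varphi_gx)/t(x)\qquad\text{for all }x\in X,\ z\in U_r(x).
\end{equation}
Then $\varphi_gU_{r'}(x)\subset U_{br'}(\varphi_gx)$ for $r'\leq r/b$, so that
\[
 D(g,h)=\varphi_{gh}-\varphi_g\circ\varphi_h
\]
is defined on $X_{r/b}$. We say that $\varphi$ has \emph{defect} at most $\eps$ if
\begin{equation}\label{eqn:defect}
 \lvert D(g,h)(z)\rvert\leq\eps\,t(\varphi_{gh}x)\qquad\text{for all }g,h\in G,\ x\in X,\ z\in U_{r/b}(x).
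\end{equation}
We call $\varphi$ \emph{proper} if $\{g:d(\varphi_go,o)\leq R\}$ is compact for every $R$. \end{defn}

\begin{thm}\label{thm:almost} For every $b\geq1$ there are positive constants $\eta,C_0,C_1,\dots$, independent of $G$, with the following property. Let $\varphi$ be a proper pseudoaction of $G$ of bound $b$, width $r\leq\eta$, and defect at most $\eps\leq\eta r$. Then there is an action $\alpha$ of $G$ on $X$ by $C^\infty$ diffeomorphisms such that $d(\alpha_gx,\varphi_gx)\leq1$ and
\begin{equation}\label{eqn:close}
 \lVert(\alpha_g-\varphi_g)^{(k)}(x)\rVert\leq C_k\,\eps\,r^{-k}\,t(\varphi_gx)/t(x)^k
\end{equation}
for all $g\in G$, $x\in X$, $k\geq0$. The action and all its derivatives in $x$ are continuous on $G\times X$. \end{thm}

\subsection*{Proof of the almost action theorem}

Fix $b$ and an integer $s>2nb$. Our cutoff function will be
\[
 c(z)=\Bigl(\frac{2t(z)}{1+z\cdot z}\Bigr)^s.
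\]
On $X$ it equals $\cosh(d(\cdot,o))^{-s}$. Being holomorphic, it cannot have compact support, but its decay will be an adequate substitute.

\begin{lem}\label{lem:cutoff} {\upshape(i)} The function $c$ is holomorphic and nowhere zero on $X_{1/4}$, and $\lvert c'(z)/c(z)\rvert\leq6s/t(x)$ for $z\in U_{1/4}(x)$.

{\upshape(ii)} If $\varphi$ is a proper pseudoaction of bound $\beta\leq2b$ and defect at most $1/2$, then $\int_Gc(\varphi_{h^{-1}}x)\,dh<\infty$ for every $x\in X$. \end{lem}

\begin{proof} (i) Put $\xi=\operatorname{Re}z$. Since $\lvert\operatorname{Im}z\rvert\leq\lvert\xi\rvert/3$, we have $\lvert z\rvert\leq\frac43\lvert\xi\rvert$ and $\operatorname{Re}(1+z\cdot z)\geq\frac89\lvert\xi\rvert^2$. Hence
\[
 \Bigl\lvert\frac{c'(z)}{c(z)}\Bigr\rvert\leq\frac{s}{\lvert t(z)\rvert}+\frac{2s\lvert z\rvert}{\lvert1+z\cdot z\rvert}\leq\frac{4s}{t(\xi)}\leq\frac{6s}{t(x)}.
\]

(ii) By \eqref{eqn:bound} each $\varphi_g$ is $\beta$-Lipschitz on $(X,d)$, and by \eqref{eqn:defect} we have $d(\varphi_g\varphi_hy,\varphi_{gh}y)\leq1$ for all $y\in X$. Thus $d(\varphi_{h^{-1}}x,o)\leq R$ implies $d(x,\varphi_ho)\leq\beta R+1$. The hyperbolic ball of radius $\beta R+1$ about $x$ can be covered by $O(e^{n\beta R})$ balls of radius $1$. If $\varphi_ho$ and $\varphi_ko$ lie in the same one, then $h\in kQ$, where $Q$ is the compact set $\{g:d(\varphi_go,o)\leq2\beta+2\}$. So the Haar measure of $\{h:d(\varphi_{h^{-1}}x,o)\leq R\}$ is at most a constant times $e^{n\beta R}$. The claim follows because $c\leq2^se^{-s\,d(\cdot,o)}$ on $X$ and $s>n\beta$. \end{proof}

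We can now write down the nonlinear counterpart of \eqref{eqn:linear}. Set
\begin{gather}
 Z(z)=\int_Gc(\varphi_{h^{-1}}z)\,dh,\qquad w(h,z)=c(\varphi_{h^{-1}}z)/Z(z),\notag\\
 F(g,h)=D(g,h)\circ\varphi_{h^{-1}},\notag\\
 u_g(z)=\int_Gw(h,z)\,F(g,h)(z)\,dh,\qquad\hat\varphi_g=\varphi_g+u_g.\label{eqn:mean}
\end{gather}
The size of $Z$ depends on the group, but it does not enter the following estimates.

\begin{lem}\label{lem:estimates} There are constants $0<\theta\leq1/48$ and $A\geq1$, depending only on $n$ and $b$, with the following property. Let $\varphi$ be a proper pseudoaction of bound $\beta\leq2b$, width $r\leq\theta$, and defect at most $\eps\leq\theta r$. Then $u_g$ is holomorphic on $X_{r/\beta^2}$ and
\begin{equation}\label{eqn:step}
 \lvert u_g(z)\rvert\leq6\eps\,t(\varphi_gx)\qquad\text{for all }x\in X,\ z\in U_{r/\beta^2}(x).
\end{equation}
Moreover, $\hat\varphi$ is a proper pseudoaction of width $\theta r$, bound $\beta+A\eps/r$, and defect at most $A\eps^2/r$. \end{lem}

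\begin{proof} The constants implicit in $O(\cdot)$ depend only on $n$ and $b$. They do not depend on $\theta$, which will be subject to finitely many smallness conditions. Fix $x\in X$ and write $x_k=\varphi_kx$ and $t_k=t(x_k)$ for $k\in G$. By \eqref{eqn:defect},
\begin{equation}\label{eqn:heights}
 t(\varphi_gx_k)\leq2t_{gk}.
\end{equation}

We first estimate the correction. Let $z\in U_{r/\beta^2}(x)$. Then $\varphi_{h^{-1}}z\in U_{r/\beta}(x_{h^{-1}})$, so \eqref{eqn:defect} and \eqref{eqn:heights} give
\begin{equation}\label{eqn:F}
 \lvert F(g,h)(z)\rvert\leq2\eps\,t_g.
\end{equation}
For small $\theta$, Lemma~\ref{lem:cutoff}(i) gives $\lvert c(\varphi_{h^{-1}}z)-c(x_{h^{-1}})\rvert\leq\frac12c(x_{h^{-1}})$. Hence $Z(z)$ converges by Lemma~\ref{lem:cutoff}(ii), $\lvert Z(z)\rvert\geq\frac12Z(x)>0$, and
\begin{equation}\label{eqn:weights}
 \int w(h,z)\,dh=1,\qquad\int\lvert w(h,z)\rvert\,dh\leq3.
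\end{equation}
This proves \eqref{eqn:step}. By dominated convergence, $u_g(z)$ is continuous in $(g,z)$ and holomorphic in $z$. It is real for real $z$, and $u_1=0$ because $D(1,h)=0$. By \eqref{eqn:step}, $\hat\varphi_g$ maps $X$ into $X$ and stays within hyperbolic distance $1$ of $\varphi_g$ there. Thus properness is preserved.

By Cauchy's estimates and \eqref{eqn:heights}, on the convex set $V_k=U_{r/(2\beta^2)}(x_k)$ we have
\begin{equation}\label{eqn:cauchy}
 \lVert\varphi_g''\rVert=O\Bigl(\frac{t_{gk}}{r\,t_k^2}\Bigr),\quad
 \lVert D(g,h)'\rVert=O\Bigl(\frac{\eps\,t_{ghk}}{r\,t_k}\Bigr),\quad
 \lVert u_g'\rVert=O\Bigl(\frac{\eps\,t_{gk}}{r\,t_k}\Bigr).
\end{equation}
The last estimate with $k=1$, together with $t_g\leq(1+12\eps)\,t(\hat\varphi_gx)$, gives the asserted bound for $\hat\varphi$.

It remains to estimate the defect. Let $f,g,h\in G$ and $z\in U_{\theta r}(x)$, and put $y=\varphi_{h^{-1}}z$ and $v=\varphi_gz$. From \eqref{eqn:bound} and \eqref{eqn:defect} we get
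\begin{equation}\label{eqn:points}
\begin{aligned}
 \varphi_hy&=z+O(\eps t_1), &\qquad \varphi_{(gh)^{-1}}v&=y+O(\eps t_{h^{-1}}),\\
 \varphi_{gh}y&=v+O(\eps t_g), & \varphi_g\varphi_hy&=v+O(\eps t_g).
\end{aligned}
\end{equation}
Also $\hat\varphi_gz=v+O(\eps t_g)$. Since $\varphi_kz=x_k+O(\theta r\,t_k)$ and $\eps\leq\theta r$, for small $\theta$ all these points lie in $V_1$, $V_{h^{-1}}$, or $V_g$, according as they are compared with $z$, $y$, or $v$. So \eqref{eqn:cauchy} applies along the segments joining them.

Write $\equiv$ for equality up to $O(\eps^2t_{fg}/r)$. Expanding $\varphi_{fgh}y-\varphi_f\varphi_g\varphi_hy$ in two ways gives the identity
\[
 D(fg,h)(y)+D(f,g)(\varphi_hy)=D(f,gh)(y)+\bigl[\varphi_f(\varphi_{gh}y)-\varphi_f(\varphi_g\varphi_hy)\bigr].
\]
The first term is $F(fg,h)(z)$. For the other three, \eqref{eqn:cauchy} and \eqref{eqn:points} give
\begin{gather*}
 D(f,g)(\varphi_hy)\equiv D(f,g)(z),\qquad D(f,gh)(y)\equiv F(f,gh)(v),\\
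 \varphi_f(\varphi_{gh}y)-\varphi_f(\varphi_g\varphi_hy)\equiv\varphi_f'(v)\,F(g,h)(z).
\end{gather*}
Therefore, uniformly in $h$,
\begin{equation}\label{eqn:cocycle}
 F(fg,h)(z)+D(f,g)(z)\equiv F(f,gh)(v)+\varphi_f'(v)\,F(g,h)(z).
\end{equation}

Next we check that the weights are almost invariant. By \eqref{eqn:points} and Lemma~\ref{lem:cutoff}(i),
\[
 c(\varphi_{(gh)^{-1}}v)=\bigl(1+O(\eps)\bigr)\,c(\varphi_{h^{-1}}z)
\]
uniformly in $h$. Integrating, and using the left invariance of $dh$ and \eqref{eqn:weights}, we get $Z(v)=(1+O(\eps))Z(z)$. Hence $w(gh,v)=(1+O(\eps))\,w(h,z)$. By \eqref{eqn:F} applied at $x_g$, we have $F(f,gh)(v)=O(\eps t_{fg})$. It follows that
\[
 \int w(h,z)\,F(f,gh)(v)\,dh\equiv\int w(gh,v)\,F(f,gh)(v)\,dh=u_f(v).
\]
Integration of \eqref{eqn:cocycle} against $w(h,z)\,dh$ thus yields
\[
 u_{fg}(z)+D(f,g)(z)\equiv u_f(v)+\varphi_f'(v)\,u_g(z).
\]
On the other hand, by \eqref{eqn:cauchy},
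\[
 \hat\varphi_f\hat\varphi_gz=\varphi_f\bigl(v+u_g(z)\bigr)+u_f\bigl(v+u_g(z)\bigr)\equiv\varphi_fv+\varphi_f'(v)\,u_g(z)+u_f(v).
\]
Combining the last two relations, we obtain
\[
 \hat\varphi_f\hat\varphi_gz\equiv\varphi_f\varphi_gz+D(f,g)(z)+u_{fg}(z)=\hat\varphi_{fg}z.
\]
Since $t_{fg}\leq2t(\hat\varphi_{fg}x)$, this is the required estimate. \end{proof}

Now take $\eta=\theta/(2A)$, and let $\varphi$ be as in the theorem. Put $\varphi^0=\varphi$, and let $\varphi^{j+1}$ be obtained from $\varphi^j$ by \eqref{eqn:mean}. Set
\[
 r_j=\theta^jr,\qquad\eps_j=2^{1-2^j}\theta^j\eps.
\]
Then $\eps_j\leq\theta r_j$, $A\eps_j^2/r_j\leq\eps_{j+1}$, and $\sum_jA\eps_j/r_j\leq2A\eta\leq1$. By induction, Lemma~\ref{lem:estimates} applies at every step, and $\varphi^j$ is a proper pseudoaction of width $r_j$, bound at most $b+1\leq2b$, and defect at most $\eps_j$.

Since $\sum_j6\eps_j\leq12\eps\leq1/4$, estimate \eqref{eqn:step} shows that $t(\varphi^j_gx)\leq2t(\varphi_gx)$ for all $j$. By Cauchy's estimates, the $k$th derivative of $\varphi_g^{j+1}-\varphi_g^j$ at $x\in X$ is then bounded by a constant depending on $k$ and $b$ times
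\[
 \eps_jr_j^{-k}\,t(\varphi_gx)/t(x)^k\leq2^{1-2^j}\theta^{-jk}\cdot\eps r^{-k}\,t(\varphi_gx)/t(x)^k.
\]
This is summable in $j$ for every $k$. Hence $\varphi^j$ converges on $G\times X$, locally uniformly with all its derivatives in $x$, to a map $\alpha$ satisfying \eqref{eqn:close}. We have $\lvert\alpha_gx-\varphi_gx\rvert\leq24\eps\,t(\varphi_gx)\leq\frac12t(\varphi_gx)$, so $\alpha_gx\in X$ and $d(\alpha_gx,\varphi_gx)\leq1$. Finally $\alpha_1=\id$, and $\alpha_{gh}=\alpha_g\alpha_h$ because $\eps_j\to0$. In particular each $\alpha_g$ is a diffeomorphism. This proves Theorem~\ref{thm:almost}.\qed

\section{The extension theorem}\label{sec:extension}

\begin{thm}\label{thm:extension} For every $n\geq2$ and $\delta>0$ there is $K>1$ such that every $K$-quasiconformal group $G$ of $S^n$ has an extension $\alpha$ with the following properties.
\begin{enumerate}
\def\labelenumi{\upshape(\roman{enumi})}
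\item Each $\alpha_g$ restricts to a $C^\infty$ diffeomorphism of $X$ which is $(1+\delta)$-bi-Lipschitz for the hyperbolic metric, and hence $(1+\delta)^{2n}$-quasiconformal.
\item There is a complete $\alpha$-invariant $C^\infty$ Riemannian metric $\met$ on $X$ with $(1+\delta)^{-1}\met_0\leq\met\leq(1+\delta)\met_0$ whose sectional curvatures lie in $[-1-\delta,-1+\delta]$.
\item The action on $X$ is continuous, and it is proper if $G$ is closed in $\Homeo(S^n)$.
\end{enumerate}
\end{thm}

\begin{rmks*} For discrete $G$ and $\delta<1$, the quotient $(X,\met)/G$ is a complete orbifold of pinched negative curvature, and $G$ acts on $S^n$ as its fundamental group acts at infinity. The geometric theory of such orbifolds thus becomes applicable to all discrete quasiconformal groups of small dilatation. For $n\geq3$ one cannot in general ask that $\met$ have constant curvature. If it did, an isometry of $(X,\met)$ onto a rescaled hyperbolic space would conjugate $G$ quasiconformally to a M\"obius group, which the examples of \cite{McK87} rule out. \end{rmks*}

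Before proving the theorem we derive from it the solution of the linearization problem.

\begin{cor}\label{cor:linear} For every $n\geq2$ there is $K>1$ such that the following holds for each $K$-quasiconformal group $G$ of $S^n$.
\begin{enumerate}
\def\labelenumi{\upshape(\roman{enumi})}
\item If $G$ has compact closure, in particular if it is finite, then it is topologically conjugate to a subgroup of $O(n+1)$.
\item If $G$ leaves a two-point set invariant, then it is topologically conjugate to a M\"obius group.
\end{enumerate}
\end{cor}

\begin{proof} Apply the theorem with $\delta=1/2$ to the closure of $G$. Then $(X,\met)$ is a Hadamard manifold of pinched negative curvature. The identity map $(X,\met_0)\to(X,\met)$ is bi-Lipschitz, so it identifies $S^n$ equivariantly with the ideal boundary of $(X,\met)$; see \cite[III.H.3]{BH99}.

In case (i), Cartan's theorem provides a fixed point $p\in X$. Sending a unit vector at $p$ to the endpoint of its geodesic ray gives an equivariant homeomorphism from the unit sphere of $T_pX$, on which $G$ acts orthogonally, onto $S^n$.

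In case (ii), $G$ preserves the unique $\met$-geodesic $\ell$ joining the two points. Every other ideal point is the endpoint of exactly one ray normal to $\ell$, namely the ray issuing from the minimum on $\ell$ of its Busemann function. This gives an equivariant continuous bijection from the unit normal bundle of $\ell$ onto the twice punctured sphere. It is a homeomorphism by invariance of domain. Parallel transport identifies the bundle with $S^{n-1}\times\R$ in such a way that $G$ acts through $O(n)\times\operatorname{Isom}(\R)$. Under the map $(\xi,\tau)\mapsto e^\tau\xi$ the latter group acts by M\"obius transformations. The conjugacy extends over the two ends. \end{proof}

\subsection*{Proof of the extension theorem}

We may assume that $G$ is closed and that $K\leq\sqrt2$. Let $\rho$ and $b$ be as in Lemma~\ref{lem:holomorphic}, let $\eta$ be the constant that Theorem~\ref{thm:almost} assigns to $b$, and put $r=\min\{\rho,\eta\}$. These numbers depend only on $n$.

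Set $\varphi_g=\ex(g)$. By \eqref{eqn:normalize}, the closed set $\{g\in G:d(\varphi_go,o)\leq R\}$ is contained in $\{a_yf:d(y,o)\leq R,\ f\in\cN_K\}$, which is compact by Lemma~\ref{lem:compact}. For $R>0$ it is a neighborhood of the identity. So $G$ is locally compact, as well as second countable, and $\varphi$ is a proper pseudoaction of width $r$ and bound $b$.

We claim that its defect is at most $\eps(K)$, where $\eps(K)$ does not depend on $G$ and tends to $0$ as $K\to1$. Consider the function
\[
 \Delta(f,f')=\sup_{z\in U_{r/b}(o)}\bigl\lvert\ex(ff')(z)-\ex(f)\bigl(\ex(f')(z)\bigr)\bigr\rvert
\]
on $\cN_{\sqrt2}\times\cN_{\sqrt2}$. It is continuous by Lemma~\ref{lem:holomorphic}, and it vanishes on $\cN_1\times\cN_1$. By Lemma~\ref{lem:compact}, its maximum $\Delta_K$ over $\cN_K\times\cN_K$ tends to $0$ as $K\to1$. Given $g,h\in G$ and $x\in X$, put $y=\varphi_hx$. In the notation of \eqref{eqn:normalize}, the naturality of $\ex$ gives
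\[
 \lvert D(g,h)(z)\rvert\leq\Delta(g_y,h_x)\,t(\varphi_gy)\leq\Delta_K\,t(\varphi_gy)\qquad\text{for }z\in U_{r/b}(x).
\]
If $\Delta_K\leq1/2$, taking $z=x$ shows that $t(\varphi_gy)\leq2t(\varphi_{gh}x)$. The claim follows with $\eps(K)=2\Delta_K$.

For $K$ close to $1$, Theorem~\ref{thm:almost} now provides a continuous action $\alpha$ on $X$ within distance $1$ of $\varphi$. In particular $\alpha$ is proper. Since $\ex(g)$ extends $g$ continuously, so does $\alpha_g$. Thus $\alpha$ is an extension of $G$, and (iii) holds.

Let $g\in G$, $x\in X$, and $y=\varphi_gx$. By \eqref{eqn:close}, the $k$th derivatives at $o$ of $a_y^{-1}\alpha_ga_x$ and of $\ex(g_x)$ differ by at most $C_k\eps(K)r^{-k}$. Together with Lemmas~\ref{lem:compact} and~\ref{lem:holomorphic}, this has two consequences, both uniform in $G$, $g$, and $x$. First, the derivatives of any given order of $a_y^{-1}\alpha_ga_x$ at $o$ are bounded. Second, as $K\to1$, the $3$-jet of this map at $o$ approaches the set of $3$-jets of elements of $\cN_1$.

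Let $\nabla$ and $\lvert\cdot\rvert_0$ be the connection and the norms defined by $\met_0$. Since $a_x$ and $a_y$ are isometries, we conclude that $\lvert\nabla^k\alpha_g^*\met_0\rvert_0$ is bounded on $G\times X$ for each $k$, and that
\begin{equation}\label{eqn:metric}
 \lvert\nabla^k(\alpha_g^*\met_0-\met_0)\rvert_0\leq\eps'(K)\qquad(k=0,1,2),
\end{equation}
where $\eps'(K)\to0$ as $K\to1$, independently of $G$. The case $k=0$ gives (i).

To obtain (ii) we average once more. Put
\[
 W(h,x)=\frac{c(\alpha_{h^{-1}}x)}{\int_Gc(\alpha_{k^{-1}}x)\,dk},\qquad\met=\int_GW(h,\cdot)\,\alpha_{h^{-1}}^*\met_0\,dh.
\]
The denominator is finite by Lemma~\ref{lem:cutoff}, because $\log c$ is Lipschitz on $(X,d)$ and $\alpha$ is within distance $1$ of $\varphi$. Lemma~\ref{lem:cutoff}(i) and Cauchy's estimates give $\lvert\nabla^kc\rvert_0=O(c)$ for each $k$. By the bounds on the derivatives of $\alpha$, the same estimate holds for $c\circ\alpha_{h^{-1}}$, uniformly in $h$. We may therefore differentiate under both integral signs, and $\lvert\nabla^kW(h,\cdot)\rvert_0=O(W(h,\cdot))$ with constants depending only on $n$ and $k$. In particular $\met$ is smooth.

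Since $\int W(h,\cdot)\,dh=1$, estimate \eqref{eqn:metric} gives $\lvert\nabla^k(\met-\met_0)\rvert_0=O(\eps'(K))$ for $k\leq2$. For $K$ close enough to $1$, this yields the comparison with $\met_0$, hence completeness, and the curvature bounds. Finally, $W(h,\alpha_gx)=W(g^{-1}h,x)$, so
\[
 \alpha_g^*\met=\int_GW(g^{-1}h,\cdot)\,\alpha_{(g^{-1}h)^{-1}}^*\met_0\,dh=\met.
\]
This proves Theorem~\ref{thm:extension}.\qed

\section{The nonextension theorem}\label{sec:counter}

Call an extension of a discrete group a \emph{convergence extension} if every sequence of distinct elements has a subsequence that collapses on the closed ball. A quasiconformal extension of a discrete group is a convergence extension. Indeed, reflection in $S^n$ turns it into a discrete quasiconformal group of $S^{n+1}$ \cite[\S35]{Vai71}.

\begin{thm}\label{thm:counter} Let $n\geq5$ and $n\equiv0$ or $1\pmod4$. There is a discrete quasiconformal group $\Gamma$ of $S^n$, isomorphic to $\Z/2*\Z/2$, which has no convergence extension, and hence no quasiconformal extension. Its infinite cyclic subgroup of index two is a M\"obius group. \end{thm}

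We shall use the following results. All manifolds in this section are topological manifolds.
\begin{enumerate}
\def\labelenumi{\upshape T\arabic{enumi}.}
\item For $n$ as in the theorem, there is a closed $n$-manifold $N$ which is homotopy equivalent to $\RP^n\#\RP^n$ but is not homeomorphic to a connected sum of two nonsimply connected manifolds. This is due to Cappell \cite{Cap74} for $n\equiv1$; see \cite{BDK07} for both cases.
\item For $n\geq5$, a closed manifold homotopy equivalent to $S^{n-1}\times S^1$ is homeomorphic to it. This is a standard consequence of topological surgery \cite{KS77} and of Shaneson's computation of the surgery groups of $\Z$ \cite{Sha69}.
\item A closed manifold of dimension $\neq4$ has a Lipschitz structure, which is unique up to bi-Lipschitz homeomorphism \cite{Sul79}.
\item The fixed set of an involution of a sphere is a mod~$2$ cohomology manifold with the mod~$2$ \v{C}ech cohomology of a sphere \cite{Bor60}. In particular, if it is disconnected then it consists of two points.
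\item Consider an isolated end of a manifold of dimension $\geq6$ with compact boundary. If the fundamental group is stable at this end, with finitely presented value $\pi$, then the end has arbitrarily small closed connected manifold neighborhoods with compact boundary and fundamental group $\pi$. If these are finitely dominated and $\tilde K_0(\Z\pi)=0$, then the end has a closed neighborhood $M\times[0,\infty)$, where $M$ is a closed manifold with fundamental group $\pi$ \cite{KS77,Sie65}.
\item A compact $h$-cobordism of dimension $\geq6$ with fundamental group $\Z/2*\Z/2$ is a product. This follows from the $s$-cobordism theorem \cite{KS77} and the vanishing of the Whitehead group \cite{Sta65}.
\end{enumerate}

\subsection*{Proof of the nonextension theorem}

\paragraph*{The group.} Let $N$ be as in T1, and write $\Gamma=\pi_1N=\langle\sigma_1\rangle*\langle\sigma_2\rangle$ with $\sigma_i^2=1$. Put $\tau=\sigma_1\sigma_2$, and give $N$ a Lipschitz structure. The double cover of $N$ corresponding to $\langle\tau\rangle$ is homotopy equivalent to $S^{n-1}\times S^1$. By T2 and T3, it is bi-Lipschitz homeomorphic to it. We may thus identify the universal cover of $N$ with $S^{n-1}\times\R$ in such a way that $\tau$ is a translation and $\sigma_1$ covers a Lipschitz involution of $S^{n-1}\times S^1$. Then $\sigma_1$ is $L$-bi-Lipschitz for some $L$. So is every element of $\Gamma$, since it has the form $\tau^j$ or $\tau^j\sigma_1$.

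The cylinder is conformally equivalent to $S^n\smallsetminus\Lambda$, where $\Lambda=\{0,\infty\}$, and points are removable for quasiconformal maps. Hence $\Gamma$ becomes a discrete quasiconformal group of $S^n$, in which $\tau$ is a dilation. We may suppose that $\infty$ is its attracting point. The group acts freely on $S^n\smallsetminus\Lambda$, with quotient $N$. Each involution in $\Gamma$ conjugates $\tau$ to $\tau^{-1}$. It therefore interchanges $0$ and $\infty$, and has no fixed point on $S^n$.

From now on we suppose that $\Gamma$ has a convergence extension. We write $Y$ for the closed ball with $\Lambda$ removed. This is a contractible manifold with boundary $S^n\smallsetminus\Lambda$.

\begin{lem}\label{lem:proper} The group $\Gamma$ acts properly and cocompactly on $Y$. Each $\sigma_i$ has exactly one fixed point $p_i$, which lies in the interior, and the action is free off the closed discrete set $\Sigma=\Gamma p_1\sqcup\Gamma p_2$. \end{lem}

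\begin{proof} The two points attached to a collapsing sequence can be read off from the action on $S^n$, so they belong to $\Lambda$. This gives properness on $Y$. It also shows that, for $y\in Y$, the points $\tau^jy$ tend to $\infty$ as $j\to+\infty$ and to $0$ as $j\to-\infty$. Choose open neighborhoods $O_0$ of $0$ and $O_\infty$ of $\infty$ in the closed ball such that $O_0\cup\tau O_0$ misses $O_\infty$. If $j$ is the largest integer with $\tau^jy\in O_0$, then $\tau^{j+1}y$ lies in the compact complement of $O_0\cup O_\infty$. This gives cocompactness.

The fixed set of $\sigma_i$ in the closed ball is nonempty by Brouwer's theorem, and it misses the boundary. Doubling the ball therefore gives an involution of $S^{n+1}$ with disconnected fixed set. By T4, $\sigma_i$ has exactly one fixed point. The last assertion follows because stabilizers are finite, and every nontrivial finite subgroup of $\Gamma$ is conjugate to exactly one of the $\langle\sigma_i\rangle$. \end{proof}

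The action need not be locally linear at $p_i$, but the following is enough for us; cf.~\cite{CDK14}.

\begin{lem}\label{lem:cone} The point $p_i$ has arbitrarily small compact contractible $\sigma_i$-invariant neighborhoods $Q_i$ such that $(Q_i\smallsetminus\{p_i\})/\sigma_i\cong M_i\times[0,\infty)$. Here $M_i$ is a closed $n$-manifold with fundamental group $\Z/2$, whose universal cover is the frontier of $Q_i$. \end{lem}

\begin{proof} Consider the end of $(Y\smallsetminus\Sigma)/\Gamma$ determined by $p_i$. Its small connected neighborhoods $V$ are doubly covered by punctured neighborhoods $\tilde V$ of $p_i$. The inverse system of the groups $\pi_1\tilde V$ is pro-trivial, because every $\tilde V$ contains a punctured ball. From the exact sequences $1\to\pi_1\tilde V\to\pi_1V\to\Z/2\to1$ we see that the fundamental group is stable at the end, with value $\Z/2$.

Let $V$ be a manifold neighborhood as in T5. Its universal cover $\tilde V$ is the union of a compact manifold and a punctured ball, so it has finitely generated homology. Since $\Z[\Z/2]$ is noetherian and $V$ is finite-dimensional, $V$ is finitely dominated \cite{Wal65}. As $\tilde K_0(\Z[\Z/2])=0$, T5 provides a neighborhood $M_i\times[0,\infty)$ of the end. Its lift near $p_i$, together with $p_i$, is a cone on the universal cover of $M_i$. We take this cone, or any smaller subcone, as $Q_i$. \end{proof}

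\paragraph*{The contradiction.} Take $Q_1$ and $Q_2$ so small that they lie in the interior of $Y$ and that their distinct translates are pairwise disjoint. Remove the interiors of all these translates from $Y$, and call the result $Y_0$. It is a deformation retract of $Y\smallsetminus\Sigma$, hence simply connected. The quotient $Y_0/\Gamma$ is a compact manifold with boundary $N\sqcup M_1\sqcup M_2$.

Choose a path in $Y_0$ from $Q_1$ to $Q_2$. By general position we may assume that it projects to a locally flat, properly embedded arc from $M_1$ to $M_2$, with a tubular neighborhood $D^n\times[0,1]$. Let $Q\subset Y$ be the union of all translates of $Q_1$ and $Q_2$ and of all lifts of this tube. The tubes join $\gamma Q_1$ to $\gamma Q_2$, one for each $\gamma\in\Gamma$. Thus the pieces of $Q$ are arranged along the Bass--Serre tree of $\langle\sigma_1\rangle*\langle\sigma_2\rangle$, which is a line. It follows that $Q$ is contractible, that its frontier $\partial Q$ is simply connected, and that $\partial Q/\Gamma$ is a connected sum $M_1\#M_2$.

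Let $Y_1$ be the closure of $Y\smallsetminus Q$. It is simply connected, because the arcs have codimension $n\geq3$. So $Y_1/\Gamma$ is a compact cobordism from $M_1\#M_2$ to $N$, and both boundary inclusions induce isomorphisms of fundamental groups. By excision,
\[
 H_*(Y_1,\partial Q)\cong H_*(Y,Q)=0.
\]
Hence the inclusion of $M_1\#M_2$ is a homotopy equivalence. By Poincar\'e duality with coefficients in $\Z\Gamma$, so is the inclusion of $N$. By T6, $N$ is homeomorphic to $M_1\#M_2$, contrary to T1. This proves Theorem~\ref{thm:counter}.\qed

\begin{cmts*} The group $\Gamma$ leaves the two-point set $\Lambda$ invariant. It is not topologically conjugate to a M\"obius group, since the cone on a conjugating homeomorphism would carry the Poincar\'e extension to a convergence extension of $\Gamma$. So in these dimensions the restriction on $K$ can be dropped neither from Theorem~\ref{thm:extension} nor from Corollary~\ref{cor:linear}(ii). The congruence condition on $n$ is used only in T1. \end{cmts*}

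\end{document}
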